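# The degree of irrationality of very general complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^{n+r}$ be a very general complex complete intersection of dimension $n$ and large degrees $d_1,\dots,d_r$. We prove that its degree of irrationality and its covering gonality each equal $d_1\cdots d_r$ minus a constant depending only on $n$ and $r$. For $r\ge2$, we show that $\operatorname{irr}(X)=d_1\cdots d_r-r(n+1)$ when $n=2$ or $r\le 3$, and that the maps of minimal degree are then linear projections. The covering gonality has the same value when $n=2$ or $r=2$.

## 1. Introduction

Let $X$ be a complex projective variety of dimension $n$. Its *degree of irrationality* $\operatorname{irr}(X)$ is the least degree of a dominant rational map $X\dashrightarrow\mathbb P^n$. Its *covering gonality* $\operatorname{cov.gon}(X)$ is the least gonality of a curve through a general point. One has $\operatorname{cov.gon}(X)\le\operatorname{irr}(X)$. See [CM] for a survey.

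Throughout, $X\subset\mathbb P^N$ is a complete intersection of type $(d_1,\dots,d_r)$, with
$$N=n+r,\qquad D=d_1\cdots d_r.$$

### Previous results

For very general hypersurfaces of degree $d\geq 2n+1$, Bastianelli, De Poi, Ein, Lazarsfeld and Ullery [BDELU] proved that $\operatorname{irr}(X)=d-1$, following [BCD]. The covering gonality of hypersurfaces was computed in [BCFS], up to an ambiguity of one in some dimensions. For general complete intersection curves with $r\ge 2$, Hotchkiss, Lau and Ullery [HLU] obtained the gonality $D-2r$ under mild degree hypotheses, extending work of Lazarsfeld and Basili.

The problem for complete intersections with $n,r\ge2$ was raised in [BDELU, Problem 4.1]. Stapleton and Ullery [SU] treated some types with an equation of degree $2$ or $3$. Chen [Che] proved multiplicative lower bounds for $n=2$ and for $r=2$. Levinson, Stapleton and Ullery [LSU] proved $\operatorname{irr}(X)\ge(1-\epsilon)D$ for very unbalanced degrees. The best general bound is due to Chen, Church and Zhao [CCZ]. For general $X$ with all $d_i\ge n$, they prove
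$$\operatorname{cov.gon}(X)\ge\big(d_1-2(n+1)\sqrt{d_1}\big)(d_2-n+1)\cdots(d_r-n+1)+1 .$$
This settles the leading term. For equal degrees $d$, it leaves a gap of order $d^{\,r-1/2}$. To my knowledge, the exact value of neither invariant was known in large degrees for any $n,r\ge2$.

### New results

In Theorems A and B, we assume that $n,r\ge2$, that $X$ is very general, and that all $d_i\ge d_0(n,r)$. No relation among the $d_i$ is required.

**Theorem A.**

1. *If $n=2$ or $r\le3$, then*
$$\operatorname{irr}(X)=d_1\cdots d_r-r(n+1).$$
*Up to birational transformations of $\mathbb P^n$, the maps of this degree are finite in number, and each is the projection from an $(r-1)$-plane.*
2. *If $n=2$ or $r=2$, then also $\operatorname{cov.gon}(X)=d_1\cdots d_r-r(n+1)$.*

For example, both invariants equal $d_1d_2-6$ for surfaces in $\mathbb P^4$.

**Theorem B.** *Put $b=((n+1)(r+1))^{r+1}$.*

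1. *There are integers $r(n+1)\le\kappa(n,r)\le\gamma(n,r)\le b$, independent of the degrees, such that*
$$\operatorname{irr}(X)=D-\kappa(n,r),\qquad \operatorname{cov.gon}(X)=D-\gamma(n,r).$$
2. *Every curve on $X$ has gonality at least $D-b$.*
3. *Every dominant rational map $X\dashrightarrow\mathbb P^n$ of degree at most $D$ is the restriction of a rational map $\mathbb P^N\dashrightarrow\mathbb P^n$ whose general fibres are $r$-planes.*
4. *We have $\kappa(n,r)>r(n+1)$ for each $n\ge3$ when $r$ is large, and for each $r\ge4$ when $n$ is large.*

By part (4), the range of Theorem A(1) cannot be enlarged to include all threefolds or all complete intersections of codimension four. Both theorems rest on the following gap theorem.

**Theorem C.** *Fix $n,r,s\ge1$. There are constants $c$ and $d_0$ with the following property. Let $X$ be very general with all $d_i\ge d_0$. Let $\varphi$ be a nonconstant rational function of degree $\delta\le sD$ on an integral curve in $X$. Then*
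$$eD-c\le\delta\le eD$$
*for some integer $1\le e\le s$, and a general fibre of $\varphi$ lies on an effective $r$-dimensional cycle of degree $e$ in $\mathbb P^N$.*

I do not compute $d_0$, nor the values of $\kappa$ and $\gamma$ outside the range of Theorem A.

### Method

The starting point is an idea of Chen and Yang [CY], who study subvarieties of low degree on hypersurfaces. Curves on a very general hypersurface have very positive canonical bundle. Castelnuovo–Halphen theory then forces a curve of low degree onto an ambient variety of *bounded* degree, whose intersection with the hypersurface can be controlled.

We apply this idea to the fibres of a pencil, in any codimension. Section 3 turns positivity into a Cayley–Bacharach condition. Sections 4 and 5 prove the required Halphen-type theorem, uniformly in the degrees, and use linkage to count the points of a fibre up to a bounded error. Section 6 shows, as in [BDELU], that the residual points cannot move. Sections 7 and 8 count them.

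### Conventions

In §§2–6 we allow $n,r\ge1$. Put
$$S_d=\bigoplus_i H^0(\mathbb P^N,\mathcal O(d_i)),\qquad \sigma=\sum_i d_i,\qquad m=\sigma-N-n.$$
Then $X=X_F$ is defined by some $F=(F_1,\dots,F_r)\in S_d$. Let $\mathbb G$ be the Grassmannian of $r$-planes. It has dimension $n(r+1)$, while the Grassmannian of $(r-1)$-planes has dimension $r(n+1)$.

We write $\operatorname{len}_p$ for the length of a scheme at $p$, which may be infinite. By Nakayama's lemma, the condition $\operatorname{len}_p\ge\ell$ depends only on the equations modulo $\mathfrak m_p^\ell$.

A finite scheme of length $\ell$ imposes independent conditions on forms of degree at least $\ell-1$. So does a union of fat points whose multiplicities sum to $\ell$. Standard facts on intersection multiplicities and Bézout's inequality are taken from [Ful].

## 2. General complete intersections and bounded families

**Lemma 2.1.** *Consider a constructible family with parameter space of dimension $h$. Put $K=h+r+1$, and let $X$ be general with all $d_i\ge K$.*

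(a) *If the members are subsets of $\mathbb P^N$ of dimension at most $r-1$, then $X$ contains at most $h$ points of each member.*

(b) *If the members are $r$-dimensional complete intersections $Y$, then $\operatorname{len}_p(X\cap Y)\le K^r\deg Y$ for all $Y$ and all $p$. In particular, $X\cap Y$ is finite.*

*Proof.* (a) A member with $h+1$ distinct marked points depends on at most $h+(h+1)(r-1)<(h+1)r$ parameters. The points impose $(h+1)r$ conditions on $F$.

(b) Work in an affine chart centred at $p$. Let $V$ be an effective cycle of pure dimension $j\ge1$ whose components contain $p$. We claim that, outside a finite union of linear subspaces of codimension at least $K$, a polynomial $P$ of degree at most $d_i$ vanishes on no component of $V$ and satisfies
$$\operatorname{mult}_p(V\cdot\operatorname{div}P)\le K\operatorname{mult}_pV.\tag{2.1}$$

Take a general linear space $\Pi\ni p$ of codimension $j-1$. The $1$-cycle $V\cdot\Pi$ has multiplicity $\operatorname{mult}_pV$ at $p$. Let $\beta$ be one of its branches at $p$, of multiplicity $\mu_\beta$. A general linear coordinate $x$ has order $\mu_\beta$ on $\beta$. Hence the linear subspace $\{P:\operatorname{ord}_\beta P\ge K\mu_\beta\}$ meets $\langle1,x,\dots,x^{K-1}\rangle$ only in zero, and so has codimension at least $K$. For $P$ outside these subspaces, the intersection is proper and
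$$\operatorname{mult}_p(V\cdot\operatorname{div}P)\le (V\cdot\operatorname{div}P\cdot\Pi)_p\le K\operatorname{mult}_pV.$$
This proves the claim.

Now fix $(Y,p)$. Let $\Sigma\subset S_d$ be the closed set where $\operatorname{len}_p(X_F\cap Y)>K^r\deg Y$, and suppose it has codimension less than $K$.

If an irreducible subset of a product has codimension less than $K$, so do its projection to the first factor and its general fibre. We can therefore choose $F_1,\dots,F_r$ successively, with $F\in\Sigma$, so that each $F_i$ avoids the exceptional subspaces for the cycle $Y\cdot\operatorname{div}F_1\cdots\operatorname{div}F_{i-1}$ near $p$. Since $Y$ is Cohen–Macaulay, length equals intersection multiplicity. Then (2.1) gives $\operatorname{len}_p(X_F\cap Y)\le K^r\deg Y$, a contradiction.

Thus $\Sigma$ has codimension at least $K$. The pairs $(Y,p)$ depend on only $h+r<K$ parameters, which proves (b). ∎

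In particular, a general $X$ of large multidegree has the following property.

> **(P)** Every $(r-1)$-plane contains at most $r(n+1)$ points of $X$. Every $r$-plane meets $X$ in a finite scheme, of length at most $((n+1)(r+1))^r$ at each point.

**Lemma 2.2.** *Fix positive integers $A$ and $g$. There is a constant $c=c(n,r,A,g)$ such that the following holds for general $X$ with all $d_i\ge c$. Let $Y$ be any complete intersection of $n$ forms of degree $A$, let $G$ be any form of degree $g$, and put $T=Y\cap V(G)$. Then $X\cap Y$ is finite, and*
$$0\le\operatorname{len}(X\cap T)-D\deg[T]_r\le c,$$
*where $[T]_r$ is the $r$-dimensional part of the fundamental cycle of $T$.*

*Proof.* By Lemma 2.1(b), $X\cap Y$ is finite, and its local lengths are bounded independently of the $d_i$. The same then holds for $X\cap T$.

Bézout's theorem gives $D\deg[T]_r=\sum_p e_p$, summed over $p\in X\cap T$. Here $e_p$ is the multiplicity of the parameter ideal $(F)\subset\mathcal O_{T,p}$ if $\dim_pT=r$, and $e_p=0$ otherwise. We have $0\le e_p\le\operatorname{len}_p(X\cap T)$, with equality on the right if $\mathcal O_{T,p}$ is Cohen–Macaulay of dimension $r$.

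The remaining points of $T$ form a set of dimension at most $r-1$. These sets vary in a constructible family, by generic flatness and openness of the fibrewise Cohen–Macaulay locus. By Lemma 2.1(a), $X$ contains a bounded number of such points. Each contributes a bounded amount to the difference. ∎

## 3. Fibres of pencils

A *pencil of degree $\delta$ on $X$* consists of a smooth connected projective curve $C$, a map $\nu:C\to X$ that is birational onto its image, and a map $\varphi:C\to\mathbb P^1$ of degree $\delta\geq 1$. Its fibres are the sets $\Gamma_u=\nu(\varphi^{-1}(u))$.

The next lemma is the Clemens–Ein–Voisin positivity statement [Ein, Voi]. We include a proof of the form we need.

**Lemma 3.1.** *Let $X$ be very general with all $d_i\ge3$. For every $\nu:C\to X$ as above, $H^0(C,\omega_C(-m))\ne0$.*

*Proof.* Put $\mathcal N_X=\nu^*T_X/T_C$ and $\mathcal N_{\mathbb P}=\nu^*T_{\mathbb P^N}/T_C$. There is an exact sequence
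$$0\to\mathcal N_X\to\mathcal N_{\mathbb P}\xrightarrow{dF}\bigoplus_i\mathcal O_C(d_i)\to0.$$
The pairs $(F,\nu)$ form countably many families. Since $F$ is very general, generic smoothness shows that $\nu$ deforms along every first-order deformation of $F$. Hence there is a linear map $w:S_d\to H^0(\mathcal N_{\mathbb P})$ with $dF(w(P))=P|_C$.

Regard $\xi\in\mathfrak{gl}_{N+1}$ as a linear vector field. The map $\xi\mapsto\xi F$ is injective, because the partial derivatives of $F_1$ form a regular sequence of degree at least $2$. So we may choose $w$ with $w(\xi F)=\xi|_C$ for all $\xi$.

For linear forms $x,y$ and $Q\in\bigoplus H^0(\mathcal O(d_i-1))$, the section $y\,w(xQ)-x\,w(yQ)$ is killed by $dF$. It is therefore a section of $\mathcal N_X(1)$. At a point $p\in C$, the values of these sections span all $w(P)(p)$ with $P(\nu(p))=0$. Taking $P=\xi F$, with $\xi$ tangent to $X$ at $\nu(p)$, shows that $\mathcal N_X(1)$ is globally generated.

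Thus the determinant of the rank $n-1$ bundle $\mathcal N_X(1)/\text{torsion}$ has a nonzero section. This determinant is a subsheaf of $\omega_C\otimes\nu^*\omega_X^{-1}(n-1)=\omega_C(-m)$. ∎

Let $\Gamma\subset\mathbb P^N$ be a nonempty finite set. It satisfies the *Cayley–Bacharach condition* $\mathrm{CB}(m)$ if every form of degree $m$ vanishing at all but one point of $\Gamma$ vanishes on $\Gamma$.

Let $\mathrm{Bs}_t$ be the common zero set of the forms of degree $t$ that vanish on $\Gamma$. These sets decrease with $t$. We have $\mathrm{Bs}_0=\mathbb P^N$, and $\mathrm{Bs}_t=\Gamma$ for $t\ge|\Gamma|$. Call $\Gamma$ *uniform* if, for each $t$, the local dimension $\dim_p\mathrm{Bs}_t$ is the same for all $p\in\Gamma$.

**Lemma 3.2.** *Let $X$ be as in Lemma 3.1, with $m\ge0$. A general fibre of a pencil of degree $\delta$ on $X$ is a uniform set of $\delta$ points satisfying $\mathrm{CB}(m)$.*

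*Proof.* Take $0\ne\omega\in H^0(\omega_C(-m))$. For a form $P$ of degree $m$, the trace of $P\omega$ under $\varphi$ is a holomorphic form on $\mathbb P^1$, hence zero. At a general $u$ this gives a relation $\sum_{p\in\Gamma_u}c_pP(p)=0$, with nonzero coefficients independent of $P$. This proves $\mathrm{CB}(m)$.

For fixed $t$, the sets $\mathrm{Bs}_t(\Gamma_u)$ form an algebraic family over a dense open subset of $\mathbb P^1$. So the function $x\mapsto\dim_{\nu(x)}\mathrm{Bs}_t(\Gamma_{\varphi(x)})$ is constant on a dense open subset of the irreducible curve $C$. Only the finitely many $t<\delta$ matter, so a general fibre is uniform. ∎

## 4. The degrees attached to a uniform set

Write $H_V$ for the Hilbert function of a reduced closed set $V\subset\mathbb P^N$. If $V$ is equidimensional, Chardin's bound [Cha] gives
$$H_V(t)\le\deg V\cdot\binom{t+\dim V}{\dim V}\le \deg V\cdot(t+1)^{\dim V}.\tag{4.1}$$
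We also need a lower bound of Chardin–Philippon type [CP]. We prove it with the classical Bezoutian.

**Lemma 4.1.** *Let $f_1,\dots,f_k$ be forms of positive degrees $a_1,\dots,a_k$, and put $\rho=\sum(a_i-1)$. Let $V$ be a reduced union of irreducible components of $V(f_1,\dots,f_k)$, all of codimension $k$. For $t\ge\rho$,*
$$H_V(t)\ge\deg V\cdot\binom{t-\rho+N-k}{N-k}.$$

*Proof.* First let $k=N$. In an affine chart containing $V$, write
$$f_i(y)-f_i(x)=\sum_jg_{ij}(x,y)(y_j-x_j),\qquad\deg g_{ij}\le a_i-1.$$
The polynomial $\Delta=\det(g_{ij})$ has degree at most $\rho$.

Fix $p\in V$ and let $\mathcal A=\mathcal O_p/(f_1,\dots,f_N)$, in the variables $y$. If $q\in V$, Cramer's rule gives $(y_j-q_j)\Delta(q,y)\in(f_1,\dots,f_N)$ for all $j$. Thus $\Delta(q,y)=0$ in $\mathcal A$ when $q\ne p$. On the other hand, $\Delta(p,y)$ is the transition determinant between the regular sequences $(y_j-p_j)$ and $(f_i)$. It therefore generates the socle of $\mathcal A$ [BH, §2.3], and in particular it is nonzero.

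Choose a linear functional on $\mathcal A$ that is nonzero on $\Delta(p,y)$, and apply it to $\Delta(x,y)$. The result is a polynomial in $x$ of degree at most $\rho$ that vanishes on $V\setminus\{p\}$ but not at $p$. Hence $H_V(t)=|V|$ for $t\ge\rho$.

For $k<N$, a general hyperplane section $V'$ satisfies the same hypotheses in $\mathbb P^{N-1}$ and has the same degree. Moreover $H_V(u)-H_V(u-1)\ge H_{V'}(u)$. Sum over $\rho\le u\le t$ and use induction on $N-k$. ∎

Let $\Gamma$ be uniform. For $1\le i\le N$, let $a_i$ be the least $t$ for which $\mathrm{Bs}_t$ has codimension at least $i$ at the points of $\Gamma$. Then $1\le a_1\le\dots\le a_N$.

Choose successively forms $f_i$ of degree $a_i$ vanishing on $\Gamma$, such that
$$Z_i=V(f_1,\dots,f_i)$$
has codimension $i$ at each point of $\Gamma$. This is possible because no component of $Z_{i-1}$ meeting $\Gamma$ lies in $\mathrm{Bs}_{a_i}$.

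The $a_i$ are analogues of Walsh's partial degrees of an irreducible variety. Part (c) below is the analogue of his converse to Bézout's inequality [Wal]. Put $\theta=(2N)^{N^2}$.

**Lemma 4.2.**

(a) *$\Gamma$ imposes independent conditions on forms of every degree at least $\sum(a_i-1)$.*

(b) *Given $t$, let $k=\#\{i:a_i\le t\}$. Let $V_t$ be the union of the codimension $k$ components of $\mathrm{Bs}_t$ that meet $\Gamma$. Then $V_t$ contains $\Gamma$ and is a union of components of $Z_k$. Moreover, $\deg V_t\le a_1\cdots a_k$ and $H_{V_t}(t)=H_\Gamma(t)$.*

(c) *$a_1\cdots a_N\le\theta\,|\Gamma|$.*

*Proof.* Part (a) is Lemma 4.1 with $k=N$.

For (b), uniformity says that $\mathrm{Bs}_t$ has codimension exactly $k$ at every point of $\Gamma$. Hence $\Gamma\subset V_t\subset\mathrm{Bs}_t\subset Z_k$. These inclusions and Bézout's inequality give the assertions.

For (c), put $\epsilon=(2N)^{-N}$. We prove by induction on $i$ that
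$$H_\Gamma(a_i-1)\ge\epsilon^i\,a_1\cdots a_i\cdot a_i^{N-i}.\tag{4.2}$$
The case $i=N$ gives (c). For $i=1$, no nonzero form of degree $a_1-1$ vanishes on $\Gamma$, so the left side is $\binom{a_1-1+N}{N}\ge a_1^N/N!$.

Assume (4.2) for some $i<N$. If $a_{i+1}\le2Na_i$, the next case follows because $H_\Gamma$ is nondecreasing.

Otherwise put $t=a_{i+1}-1$. Then $V_t$ has codimension $i$ and contains $\Gamma$. By (4.1),
$$\deg V_t\cdot a_i^{N-i}\ge H_{V_t}(a_i-1)\ge H_\Gamma(a_i-1),$$
so $\deg V_t\ge\epsilon^ia_1\cdots a_i$. Also $\sum_{j\le i}(a_j-1)\le a_{i+1}/2$. Lemma 4.1 now gives
$$H_\Gamma(t)=H_{V_t}(t)\ge\deg V_t\,\frac{(a_{i+1}/2)^{N-i}}{(N-i)!}\ge\epsilon^{i+1}a_1\cdots a_i\,a_{i+1}^{N-i}.$$
This is (4.2) for $i+1$. ∎

## 5. Proof of Theorem C

In this section, order the degrees so that $d_1\le\dots\le d_r$. The next lemma handles all relative sizes of the degrees at once.

**Lemma 5.1.** *Let $M,\eta>0$, and suppose $d_1\ge\max\{2n,\,M(2N)^r/\eta\}$. Let $a_1\le\dots\le a_N$ be positive integers such that*

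(i) $\sum a_i\ge\sigma-n$;

(ii) $\prod a_i\le MD$;

(iii) $\prod_{a_i\le d_j}a_i\ge\eta\,d_1\cdots d_j$ *for every $j$ with $d_j<a_N$.*

*Then $d_j/(2N)\le a_{n+j}\le d_j$ for $1\le j\le r$. Consequently, $a_1\cdots a_n\le M(2N)^r$.*

*Proof.* Use descending induction on $j$. By (i), (ii) and the bounds for larger indices,
$$\sum_{i\le n+j}a_i\ge d_1+\dots+d_j-n\ge \frac{d_j}2,\qquad\prod_{i\le n+j}a_i\le M(2N)^{r-j}d_1\cdots d_j.$$
The first inequality gives $a_{n+j}\ge d_j/(2N)$. If $a_{n+j}>d_j$, then (iii) gives
$$\prod_{i\le n+j}a_i\ge\eta\,d_1\cdots d_j\cdot a_{n+j}>M(2N)^rd_1\cdots d_j.$$
This contradicts the second inequality. The last assertion follows from (ii). ∎

Let $\Gamma\subset X$ be a uniform set satisfying $\mathrm{CB}(m)$, with $|\Gamma|\le sD$. We compare its sequence $(a_i)$ with these hypotheses.

The set $\Gamma$ does not impose independent conditions in degree $m$. So Lemma 4.2(a) gives $\sum(a_i-1)>m$, which implies (i). Lemma 4.2(c) gives (ii) with $M=s\theta$.

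For (iii), put $X_j=V(F_1,\dots,F_j)$. Since $\mathrm{Bs}_{d_j}\subset X_j$, Lemma 4.2(b) shows:

> $(*)$ If $d_j<a_N$, then $X_j$ contains a positive-dimensional variety of degree at most $\prod_{a_i\le d_j}a_i$.

So (iii) follows from the next lemma. A sharper version is [CCZ, Theorem A], but this form follows directly from our setup.

**Lemma 5.2.** *Put $\eta=\theta^{-1}(2N)^{-N}$. Suppose $d_1$ is large in terms of $N$ and $F$ is very general. For each $j\le r$, every positive-dimensional subvariety of $X_j$ has degree at least $\eta\,d_1\cdots d_j$.*

*Proof.* Induct on $r$ with $N$ fixed, so that the assertion is known for $j<r$. Let $\delta\le D$ be the least degree of a positive-dimensional subvariety of $X$. By slicing, it is attained by a curve. A general pencil of hyperplanes and Lemma 3.2 give a uniform set $\Gamma\subset X$ of $\delta$ points satisfying $\mathrm{CB}(m)$.

If $d_r<a_N$, then $(*)$ and minimality give $\delta\le a_1\cdots a_{N-1}\le\theta\delta/a_N$. This is impossible once $d_r\ge\theta$. Thus (iii) is vacuous for $j=r$. It holds for $j<r$ by $(*)$ and induction. Lemmas 4.2(c) and 5.1 now give
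$$\theta\delta\ge\prod a_i\ge D/(2N)^r.\qquad ∎$$

We also use the Cayley–Bacharach theorem of Davis, Geramita and Orecchia ([DGO]; see [EGH, Theorem CB7]).

> Let $Z\subset\mathbb P^N$ be a finite complete intersection of forms of degrees $e_1,\dots,e_N$, and put $\tau=\sum e_i-N-1$. Let $\Gamma\subset Z$ be a subscheme, and let $\Gamma'$ be the residual subscheme, defined by the annihilator of the ideal of $\Gamma$ in $\mathcal O_Z$. For $0\le m\le\tau$,
> $$h^0(\mathcal I_{\Gamma'}(\tau-m))-h^0(\mathcal I_Z(\tau-m))=h^1(\mathcal I_\Gamma(m)).$$

*Proof of Theorem C.* Let $\Gamma$ be a general fibre. By Lemma 3.2, it is uniform, has $\delta$ points, and satisfies $\mathrm{CB}(m)$.

**Step 1: $\Gamma$ lies on a complete intersection of dimension $r$ and bounded degree.** By Lemma 5.2 and $(*)$, Lemma 5.1 applies. It gives
$$a_1\cdots a_n\le A:=s\theta(2N)^r.$$
The components of $Z_n$ that meet $\Gamma$ form a set of pure dimension $r$ and degree at most $A$. This set is cut out set-theoretically by forms of degree $A$, as one sees by taking cones over general projections. So $n$ general such forms define a complete intersection $Y\supset\Gamma$ of dimension $r$.

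Put $g=nA+n-1$, and take $c$ from Lemma 2.2. The numbers $A,g,c$ depend only on $n,r,s$.

**Step 2: linkage.** The scheme $Z=X\cap Y$ is a finite complete intersection with $\tau=\sigma+nA-N-1$. Thus $\tau-m=g$.

The ideal in $\mathcal O_Z$ of the scheme residual to $\Gamma$ is $\bigoplus_{p\in\Gamma}\operatorname{soc}\mathcal O_{Z,p}$. Each of these socles is one-dimensional. The condition $\mathrm{CB}(m)$ says that
$$h^1(\mathcal I_{\Gamma\setminus p}(m))=h^1(\mathcal I_\Gamma(m))-1\qquad\text{for all }p\in\Gamma.$$
Apply the Cayley–Bacharach theorem to $\Gamma$ and to each $\Gamma\setminus p$. It shows that a general form $G$ of degree $g$ vanishing on the residual of $\Gamma$ is nonzero in $\mathcal O_{Z,p}$ for every $p\in\Gamma$. Therefore
$$G\cdot\mathcal O_Z=\bigoplus_{p\in\Gamma}\operatorname{soc}\mathcal O_{Z,p}.$$

**Step 3: counting.** Put $T=Y\cap V(G)$. By Step 2,
$$\operatorname{len}(X\cap T)=\operatorname{len}Z-\delta=D\deg Y-\delta.$$
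The cycle $W=[Y]-[T]_r$ is effective. Let $e$ be its degree. Lemma 2.2 gives $0\le eD-\delta\le c$. Hence $e\ge1$, and $e\le s$ once $D>c$.

Finally, let $p\in\Gamma$. Then $G\ne0$ in $\mathcal O_{Y,p}$. Since $Y$ has no embedded components, $G$ is nonzero in the local ring of $Y$ at the generic point of some component through $p$. That component occurs in $W$. So $\Gamma\subset\operatorname{Supp}W$. ∎

Theorem C also extends the linear-section theorem of [CY] to complete intersections of large multidegree (compare [CCZ, Question 6.7]).

**Corollary 5.3.** *Take $X$ and $c$ as in Theorem C with $s=2$, and assume $D>2c$. Every positive-dimensional subvariety $V\subset X$ of degree less than $2D-c$ is the intersection of $X$ with a linear space of dimension $\dim V+r$.*

*Proof.* Apply Theorem C to a pencil of hyperplanes on a general curve section of $V$. Then $e=1$. So $\deg V\ge D-c$, and a general finite linear section of $V$ lies in an $r$-plane. Hence $V$ lies in a linear space $\Pi$ of dimension $\dim V+r$.

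By (P), $X\cap\Pi$ is a complete intersection of dimension $\dim V$ and degree $D$. The cycle residual to $V$ has degree at most $c<D-c$. By the degree bound just proved, it is zero. Thus $X\cap\Pi$ is generically reduced and Cohen–Macaulay, and so equals $V$. ∎

## 6. Maps of degree at most $D$

From now on, $X$ is very general. Its degrees are large enough that (P) holds, Theorem C holds with $s=1$, and $D-c>\max\{c,r(n+1)\}$. In particular, every curve on $X$ has gonality greater than $c$. Recall that the image of a curve under a nonconstant map has gonality at most that of the source.

**Proposition 6.1.** *Let $(\nu,\varphi)$ be a pencil of degree $\delta\le D$ on $X$. There are a nonconstant morphism $\mathbb P^1\to\mathbb G$, $u\mapsto\Lambda_u$, and an effective zero-cycle $R$ such that*
$$[X\cap\Lambda_u]=\nu_*\varphi^*(u)+R\qquad\text{for all }u.$$
*The support of $R$ spans a linear space of dimension at most $r-1$, and $D-\delta=\deg R\le b$.*

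*Proof.* By Theorem C, a general fibre lies in an $r$-plane $\Lambda_u$ and has at least $D-c$ points. By (P), it spans $\Lambda_u$. This defines the morphism. It is nonconstant because each $X\cap\Lambda_u$ is finite.

The scheme $I=\{(x,u):x\in X\cap\Lambda_u\}$ is cut out by $r$ equations in a $\mathbb P^r$-bundle over $\mathbb P^1$, and its fibres are finite. So it is finite and flat of degree $D$ over $\mathbb P^1$. The curve $C$ maps birationally onto a component $C'$ of $I$.

The cycle $[I]-[C']$ has degree at most $c$ over $\mathbb P^1$. Its components therefore have gonality at most $c$, so they map to points of $X$. Hence $[I]-[C']=R\times\mathbb P^1$ for some $R$, which gives the formula.

The support of $R$ lies in two distinct $r$-planes, and hence in an $(r-1)$-plane. By (P),
$$\deg R\le r(n+1)\big((n+1)(r+1)\big)^r\le b.\qquad ∎$$

This proves Theorem B(2).

Next we use congruences of linear spaces, following [BCD, BDELU, LSU]. Let $\lambda:\mathbb P^n\dashrightarrow\mathbb G$, $y\mapsto\Lambda_y$, be a rational map. Resolve it to a morphism from a smooth projective variety $B$. Let $\mathcal L\to B$ be the corresponding $\mathbb P^r$-bundle, with its evaluation map $\mu:\mathcal L\to\mathbb P^N$. We call $\lambda$ a *congruence of order one* if $\mu$ is birational.

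For any $\lambda$, property (P) shows that $\mu^{-1}(X)$ is finite and flat of degree $D$ over $B$. Its class is $D\mu^*H^r$, where $H$ is the hyperplane class. Intersecting with $\mu^*H^n$ gives an equality of cycles
$$\mu_*[\mu^{-1}(X)]=\deg\mu\cdot[X],\tag{6.1}$$
where $\deg\mu=0$ if $\mu$ is not dominant.

**Proposition 6.2.**

(a) *Let $f:X\dashrightarrow\mathbb P^n$ be dominant of degree at most $D$. Its general fibres span $r$-planes $\Lambda_y$ that form a congruence of order one. There is a fixed effective zero-cycle $R$ with $[X\cap\Lambda_y]=f^{-1}(y)+R$ for general $y$.*

(b) *Conversely, suppose that a congruence of order one satisfies $[X\cap\Lambda_y]\ge R$ for general $y$, with $R$ a fixed effective zero-cycle. Then $\operatorname{irr}(X)\le D-\deg R$.*

*Proof.* (a) By Bertini's theorem, the preimage of the line through two general points of $\mathbb P^n$ is an irreducible curve. It carries a pencil of degree $\deg f$. By Proposition 6.1, the two fibres span $r$-planes and have the same residual cycle $R$. It follows that
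$$[\mu^{-1}(X)]=[X']+R\times B,$$
where $X'$ is the graph of $f$. Then (6.1) gives $\deg\mu=1$.

(b) By (6.1), some component of $\mu^{-1}(X)$ maps birationally onto $X$. It dominates $B$ by flatness. It is not a component of $R\times B$, so its degree over $B$ is at most $D-\deg R$. ∎

In (a), the fibre of $\mu$ over a general point of $X$ is a single point. By Zariski's main theorem, $\mu^{-1}$ is defined there. So $f$ is the restriction of the composite $\mathbb P^N\dashrightarrow\mathcal L\to B\to\mathbb P^n$. This proves Theorem B(3).

## 7. Proof of Theorem A

Assume $r\ge2$. We first construct the projections. For curves, the corresponding secant planes are studied in [HLU].

**Lemma 7.1.** *Put $L=r(n+1)$. A general $X$ of large multidegree meets some $(r-1)$-plane in $L$ distinct points. Hence $\operatorname{irr}(X)\le D-r(n+1)$.*

*Proof.* Consider tuples $(\Pi,p_1,\dots,p_L,F)$, where $\Pi$ is an $(r-1)$-plane and the $p_i$ are distinct points of $\Pi\cap X_F$. They form an irreducible variety of dimension
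$$L+L(r-1)+\dim S_d-Lr=\dim S_d.$$
To show that it dominates $S_d$, it suffices to find an isolated point in one fibre.

Let $\Pi$ correspond to $E\subset\mathbb C^{N+1}$, and put $Q=\mathbb C^{N+1}/E$. For general $v_i\in E$ and $h_i\in Q^*$, the $L$ tensors $v_i\otimes h_i$ form a basis of $E\otimes Q^*$. The points $p_i=[v_i]$ are distinct because $r\ge2$.

By prescribing first-order jets, choose $F$ so that $X_F$ is smooth of dimension $n$ at each $p_i$, with tangent space contained in $\{h_i=0\}$ and meeting $\Pi$ only at $p_i$.

A tangent vector to the fibre over $F$ consists of a motion $\psi\in\operatorname{Hom}(E,Q)$ of $\Pi$, together with compatible motions of the $p_i$ along $X_F$. Compatibility gives $h_i(\psi(v_i))=0$ for all $i$, so $\psi=0$. Each $p_i$ then moves tangentially to both $\Pi$ and $X_F$, so its motion is zero. The point is therefore isolated.

By (P), projection from such a plane has finite fibres on a general $X$. Its degree is at most $D-L$. ∎

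For the lower bound, let $\Phi_L$ be the set of flags $\Pi\subset\Lambda$, of dimensions $r-1$ and $r$, with the following property: $X\cap\Lambda$ contains a scheme of length $L$ that is supported on $\Pi$ and has embedding dimension at most $2$ at each point.

**Lemma 7.2.** *If $X$ is general with all $d_i\ge L$, then $\dim\Phi_L\le r(n+1)+n-L$.*

*Proof.* By Briançon's theorem [Bri], the length $\ell$ subschemes of $\mathbb A^2$ supported at the origin form a family of dimension $\ell-1$.

Consider a length $\ell$ subscheme of $\mathbb A^r$, supported at the origin, of embedding dimension at most $2$. Some coordinate projection embeds it in $\mathbb A^2$. It is determined by its image together with $r-2$ elements of the maximal ideal of that image. So these schemes depend on at most $(r-1)(\ell-1)$ parameters. Letting the support move in $\Pi$ gives at most $(r-1)\ell$ parameters.

Flags depend on $r(n+1)+n$ parameters. For a given flag, the length $L$ schemes in question depend on at most $(r-1)L$ parameters. Each imposes $rL$ conditions on $F$. The bound follows. ∎

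We apply this lemma only for $L\le b$.

*Proof of Theorem A(1).* Let $f$ have minimal degree $D-L$. By Lemma 7.1 and Theorem B(2), we have $r(n+1)\le L\le b$. Take $\Lambda_y$ and $R$ from Proposition 6.2.

The planes $\Lambda_y$ sweep out $\mathbb P^N$. So they form an $n$-dimensional family, and a general one is not contained in the tangent space of $X$ at any point of $R$. At these points, $X\cap\Lambda_y$ therefore has embedding dimension at most $\min\{n,r-1\}\le2$.

Let $j\le r-1$ be the dimension of the span of $\operatorname{Supp}R$. The hyperplanes of $\Lambda_y$ containing this span form a family of dimension $r-1-j$. Each gives a flag in $\Phi_L$. By Lemma 7.2,
$$n+(r-1-j)\le r(n+1)+n-L.$$
Hence $L=r(n+1)$ and $j=r-1$.

All the $\Lambda_y$ therefore contain one $(r-1)$-plane $\Pi$. Since the congruence has order one, $y\mapsto\Lambda_y$ is birational onto the $\mathbb P^n$ of $r$-planes through $\Pi$. Under this identification, $f$ is the projection from $\Pi$.

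Distinct centres $\Pi$ give disjoint $n$-dimensional constructible subsets of $\Phi_L$. As $\dim\Phi_L\le n$, there are only finitely many centres. ∎

*Proof of Theorem A(2).* Write $\operatorname{cov.gon}(X)=D-L$. Again $r(n+1)\le L\le b$.

A general point of $X$ lies on a curve of gonality $D-L$. It therefore lies on one of the planes $\Lambda_u$ given by Proposition 6.1. The scheme $X\cap\Lambda_u$ has embedding dimension at most $\min\{n,r\}=2$, and $R$ is supported on a hyperplane of $\Lambda_u$. So $\Lambda_u$ belongs to a flag in $\Phi_L$.

Thus the finite sets $X\cap\Lambda$, for flags in $\Phi_L$, cover a dense subset of $X$. This forces $\dim\Phi_L\ge n$. Lemma 7.2 then gives $L\le r(n+1)$. ∎

## 8. Proof of Theorem B(1) and B(4)

### Independence of the degrees

The deficits $D-\operatorname{irr}(X)$ and $D-\operatorname{cov.gon}(X)$ lie between $r(n+1)$ and $b$. We show that each is a well-defined nondecreasing function of the degrees.

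Fix $1\le L\le b$. A *configuration* is a triple $q=(\lambda,R,x)$. Here $R=\sum\ell_ip_i$ is an effective zero-cycle of degree $L$ on $\mathbb P^N$, and $x$ is a point outside its support. There are two types:

- **Type I:** $\lambda$ is a congruence of order one.
- **Type II:** $\lambda:\mathbb P^1\to\mathbb G$ is a morphism, and $x$ lies on some but not all of its planes.

Say that $F$ *fits* $q$ if $F(x)=0$ and the general plane $\Lambda$ of $\lambda$ satisfies $\operatorname{len}_{p_i}(X_F\cap\Lambda)\ge\ell_i$ for all $i$.

The configurations of each type are parametrized by countably many varieties $Q$. We may assume that on each $Q$ the $\ell_i$ are constant, and that $x$ and the $p_i$ are morphisms to a single affine chart. The fitting pairs form a constructible set $I_d(Q)\subset Q\times S_d$. It maps to the irreducible variety
$$\mathcal X_d=\{(x,F):F(x)=0\}.$$

**Lemma 8.1.** *Let the degrees be large as in §6. If some $I_d(Q)$ of type I dominates $\mathcal X_d$, then $\operatorname{irr}(X)\le D-L$ for very general $X$. If none does, then $\operatorname{irr}(X)>D-L$ for very general $X$. The same holds for type II and covering gonality.*

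*Proof.* Suppose that some $I_d(Q)$ dominates. For type I, apply Proposition 6.2(b).

For type II, take a configuration fitted by $F$ at a general point $x\in X$. The curve $\{(z,u):z\in X\cap\Lambda_u\}$ is finite and flat of degree $D$ over $\mathbb P^1$, and its cycle contains $R\times\mathbb P^1$. A component through a point $(x,u)$ is not contracted in $X$, since $x$ does not lie on every $\Lambda_u$. Its image is a curve through $x$ of gonality at most $D-L$.

Now suppose that no $I_d(Q)$ of the given type dominates. For very general $F$, the points $x$ of the configurations fitted by $F$ then lie in a countable union $\Omega$ of proper closed subsets of $X$.

For type I, suppose $\operatorname{irr}(X)\le D-L$. Proposition 6.2(a), after decreasing $R$ to degree $L$, gives a configuration at every point of $X$ outside $R$. This is a contradiction.

For type II, suppose $\operatorname{cov.gon}(X)\le D-L$. Take a curve of gonality at most $D-L$ through a very general point of $X$. Proposition 6.1 provides $\lambda$ and $R$, and we decrease $R$ to degree $L$. A very general point of this curve lies outside $\Omega$ and outside the finite set $X\cap\bigcap_u\Lambda_u$. It gives a configuration of type II, again a contradiction. ∎

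**Lemma 8.2.** *Suppose $d_i'\ge d_i\ge b^2$ for all $i$. If $I_d(Q)$ dominates $\mathcal X_d$, then $I_{d'}(Q)$ dominates $\mathcal X_{d'}$.*

*Proof.* Dehomogenize in the chosen chart, so that $S_d\subset S_{d'}$. Record the value $F(x)$ and the Taylor expansions of $F$ modulo $\mathfrak m_{p_i}^L$. This defines a map of trivial vector bundles over $Q$,
$$j_d:Q\times S_d\longrightarrow Q\times J.$$
It is surjective because $d_i\ge L^2$, and $j_{d'}$ extends it.

Whether $F$ fits $q$ depends only on $j_d(q,F)$. So $I_d(Q)$ and $I_{d'}(Q)$ are the preimages of the same constructible subset of $Q\times J$. Choose an irreducible locally closed piece $E$ of this subset such that $I=j_d^{-1}(E)$ dominates $\mathcal X_d$. Put $I'=j_{d'}^{-1}(E)$. Both $I$ and $I'$ are irreducible, and
$$\dim I'-\dim\mathcal X_{d'}=\dim I-\dim\mathcal X_d.$$

The fibre of $I$ over a general $(x,F)\in\mathcal X_d$ is nonempty and has this dimension. It is also the fibre of $I'$ over $(x,F)\in\mathcal X_{d'}$. By the theorem on fibre dimensions, $I'$ dominates $\mathcal X_{d'}$. ∎

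By Lemma 8.1, each deficit has a well-defined very general value for every large multidegree. By Lemma 8.2, this value is nondecreasing in each $d_i$. As a bounded integer-valued function, it attains its maximum at some multidegree. It is then constant for all larger multidegrees. This proves Theorem B(1). ∎

### Failure of the formula $\kappa=r(n+1)$

We construct centres of projection that have high contact with $X$ at a single point $p$.

*Fix $n\ge3$.* Let $k$ be the largest integer with $\binom{n+k-1}{n}\le r$. Then there are $n+1$ independent linear forms whose restrictions to $X$ lie in $\mathfrak m_p^k$. They define an $(r-1)$-plane $\Pi$.

For each $r$-plane $\Lambda\supset\Pi$, the scheme $X\cap\Lambda$ is cut out in $X$ by $n$ elements of $\mathfrak m_p^k$. So it has length at least $k^n$ at $p$. Hence, as $r\to\infty$,
$$\kappa(n,r)\ge k^n=(1+o(1))\,n!\,r.$$
Since $n!>n+1$, this eventually exceeds $r(n+1)$.

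*Fix $r\ge4$.* We use [DM, Théorème 2.1]: a subscheme of $\mathbb P^M$ defined by $t$ forms of degrees $e_i\ge2$ contains a $j$-plane whenever
$$(j+1)(M-j)\ge\sum_i\binom{e_i+j}{j}\qquad\text{and}\qquad M\ge2j+t.$$
Apply this in $\mathbb P(T_pX)=\mathbb P^{n-1}$, with $j=r-2$, to the homogeneous Taylor terms of $F_1,\dots,F_r$ of degrees $2,\dots,k-1$. As $n\to\infty$, both inequalities hold for some $k$ with
$$k^{r-1}=(1+o(1))\,\frac{(r-1)\,(r-1)!}{r}\,n.$$

We obtain an $(r-1)$-plane $\Pi\ni p$ on which every $F_i$ vanishes to order at least $k$ at $p$. Let $\Lambda\supset\Pi$ be an $r$-plane, and let $z=0$ be the equation of $\Pi$ in $\Lambda$. The parameter ideal $(F)\subset\mathcal O_{\Lambda,p}$ lies in $(z)+\mathfrak m_p^k$, which has multiplicity $k^{r-1}$. Thus $\operatorname{len}_p(X\cap\Lambda)\ge k^{r-1}$, and so $\kappa(n,r)\ge k^{r-1}$.

For $r\ge4$ we have $(r-1)(r-1)!>r^2$, so this bound eventually exceeds $r(n+1)$. This proves Theorem B(4). ∎
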